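\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\spa}{span}

\begin{document}

\title{Congruence of elliptic isometric embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yau asked whether two isometric embeddings of a compact manifold that are
elliptic in the sense of Tanaka must be congruent. We show that the answer
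is negative in every dimension $n\geq4$, already in codimension two, and
that some nearly round spheres can be bent through elliptic embeddings in
codimension five. We also prove a version of Cohn-Vossen's theorem in
codimension two: for $n\geq5$, a compact elliptic submanifold is rigid
unless it fibers over a surface of nonpositive Euler characteristic.
\end{abstract}

\section{Introduction}

The model for global rigidity results is the theorem of Cohn-Vossen
\cite{CV} and Herglotz \cite{He}, by which a closed surface of positive
curvature in $\R^3$ is determined by its metric up to rigid motions. Behind
it lies the fact that the isometric embedding system is elliptic along such
a surface. Tanaka \cite{Ta} found the condition that plays this role in
arbitrary dimension and codimension; see also \cite{CH} and \cite{KT}. He
proved that, if a compact elliptic submanifold is infinitesimally rigid,
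then any two embeddings that are $C^3$-close to it and induce the same metric
are congruent. Looking for the right generalization of Cohn-Vossen's
theorem, Yau then posed the following as the first question of Problem~55 in
\cite{Yau}:

\medskip
\noindent{\it Are any two elliptic isometric embeddings of a compact
Riemannian manifold into $\R^N$ congruent?}
\medskip

For hypersurfaces of dimension $n\geq3$ the answer is affirmative by a
theorem of Sacksteder \cite{Sa}. In codimension two and dimension $n\geq5$,
Dajczer and Gromoll \cite{DG}, and later Florit and Guimar\~aes \cite{FG},
showed that any two isometric immersions of a compact manifold extend,
locally on an open dense subset, to possibly singular isometric submanifolds
of larger dimension. These results do not say how the local pieces fit
together. As far as we know, Yau's question has remained open in every
codimension greater than one. Our purpose here is to answer it.

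\medskip

All manifolds are smooth, connected and without boundary. An immersion
$f\colon M^n\to\R^{n+p}$, $p\geq1$, is {\it elliptic} if the shape operator
$A_\zeta$ of each nonzero normal vector $\zeta$ has two nonzero eigenvalues
of the same sign, that is, if $\la A_\zeta\,\cdot\,,\cdot\,\ra$ is definite
on some plane. Two immersions are {\it congruent} if they differ by a rigid
motion, and $f$ is {\it rigid} if every isometric immersion of $M^n$ into
$\R^{n+p}$ is congruent to $f$.

\begin{theorem}\label{counter}
Given $n\geq4$ and $k\geq2$, there is a real analytic metric on
$\T^2\times\Sp^{n-2}$ that has $k$ real analytic elliptic isometric
embeddings into $\R^{n+2}$ with pairwise noncongruent images. The same holds
with $\R^{n+p}$ in place of $\R^{n+2}$ whenever $2<p<(n-1)(n-4)/2$.
\end{theorem}

This determines both the dimensions and the codimensions in which
ellipticity implies uniqueness.

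\begin{corollary}\label{answer}
Yau's question has an affirmative answer for all submanifolds of dimension
$n$ if and only if $n\leq3$. It has an affirmative answer for all
submanifolds of codimension $p$ if and only if $p=1$.
\end{corollary}

The examples in codimension two are elementary. They are sphere bundles over
a torus, contained in a deformable locally convex hypersurface of rank two.
Most of our work goes into showing that, for $n\geq5$, every example has a
similar structure. The second immersion below is not assumed to be elliptic.

\begin{theorem}\label{main}
Let $f,\hat f\colon M^n\to\R^{n+2}$, $n\geq5$, be noncongruent isometric
immersions of a compact manifold, with $f$ elliptic. Then:
\begin{enumerate}
\item[$(i)$] $M^n$ is a fiber bundle with connected fibers over a closed
surface $\Sigma$ with $\chi(\Sigma)\leq0$.
\item[$(ii)$] There are an isometric embedding $j\colon M^n\to N^{n+1}$ and
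isometric immersions $F,\hat F\colon N^{n+1}\to\R^{n+2}$ such that
$f=F\circ j$ and $\hat f=\hat F\circ j$. The second fundamental forms of $F$
and $\hat F$ are everywhere semidefinite of rank two, and the kernels of their
restrictions to $M^n$ are the tangent spaces of the fibers.
\item[$(iii)$] Outside finitely many fibers, no isometry of the normal
spaces takes the second fundamental form of $f$ to that of $\hat f$.
\end{enumerate}
\end{theorem}

Thus ellipticity turns the local extensions of \cite{DG} and \cite{FG} into
a single regular one. We obtain at once a version of Cohn-Vossen's theorem
that needs neither infinitesimal rigidity nor closeness of the immersions.

\begin{corollary}\label{cv}
A compact elliptic submanifold $M^n$ of $\R^{n+2}$, $n\geq5$, is rigid if
its first Betti number vanishes, and in particular if its Ricci curvature is
positive. It is also rigid if there is one point at which no shape operator
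has rank two.
\end{corollary}

In large codimension even the strongest assumptions of this kind on the
topology and the curvature are not enough.

\begin{theorem}\label{spheres}
For $n\geq7$ there are real analytic metrics on $\Sp^n$, arbitrarily
$C^\infty$-close to the round one, that have a real analytic one-parameter
family of elliptic isometric embeddings into $\R^{n+5}$ with pairwise
noncongruent images.
\end{theorem}

In particular, infinitesimal rigidity cannot be dropped from Tanaka's
theorem. We do not know whether Theorem~\ref{main} holds for $n=4$, or
whether compact simply connected elliptic submanifolds are rigid in
codimensions three and four.

\medskip

Section~\ref{ell} contains the one algebraic fact about ellipticity that we
need. Theorems~\ref{counter} and \ref{spheres} are proved in
Section~\ref{ex}. In Section~\ref{pairs} we describe an isometric pair in
codimension two on the open set where its second fundamental forms differ.
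In Section~\ref{global} we continue this description across the boundary of
that set and prove Theorem~\ref{main}.

\section{The ellipticity condition}\label{ell}

For an elliptic immersion the map $\zeta\mapsto A_\zeta$ is injective, and
$A_\zeta$ has rank at least two for $\zeta\neq0$. Two independent normal
vectors need more room.

\begin{lemma}\label{four}
Let $f$ be elliptic, and let $\xi,\eta$ be linearly independent normal
vectors at $x\in M^n$. Then $\ker A_\xi\cap\ker A_\eta$ has codimension at
least four in $T_xM$.
\end{lemma}

\begin{proof}
Otherwise the forms $\la A_\zeta\,\cdot\,,\cdot\,\ra$, for
$0\neq\zeta\in\spa\{\xi,\eta\}$, descend to a space of dimension at most
three. Consider the set of those $\zeta$ whose form is positive definite on
some plane, and the set of those whose form is negative definite on some
plane. These sets are open, cover the punctured plane, and are exchanged by
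$\zeta\mapsto-\zeta$. They are disjoint, since two planes in such a space
share a line. This contradicts connectedness.
\end{proof}

\begin{corollary}\label{mixed}
In the situation of Lemma~\ref{four}, assume that $D=\ker A_\eta$ has
codimension two. Then $A_\xi(D)$ is not orthogonal to any hyperplane of
$T_xM$.
\end{corollary}

\begin{proof}
If it were, $A_\xi$ would vanish on a subspace of codimension at most one in
$D$, hence of codimension at most three in $T_xM$.
\end{proof}

\section{Noncongruent elliptic embeddings}\label{ex}

Following \cite{DG}, we obtain deformations of a compact manifold by placing
it as a hypersurface of a noncompact deformable submanifold. The point is to
choose both so that the resulting maps are elliptic and injective.

\subsection*{Sphere bundles over the torus}

We use the classical bending of surfaces of revolution, applied to two
rotations at once. The resulting hypersurfaces belong to the class studied
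by Sbrana and Cartan; see \cite{DFT}.

Let $\T^2=\R^2/2\pi\mathbb{Z}^2$ and
$N^{n+1}=\T^2\times(-1,1)\times\R^{n-2}$, with coordinates
$\theta=(\theta_1,\theta_2)$ and $y=(t,w)$. For positive integers $a,b$,
define $F_{a,b}\colon N^{n+1}\to\C^2\times\R^{n-2}=\R^{n+2}$ by
$$
F_{a,b}(\theta,t,w)=\Big(\frac{1+t}{a}\,e^{ia\theta_1},\
\frac{1-t}{b}\,e^{ib\theta_2},\ w\Big).
$$
This is an immersion with induced metric
\begin{equation}\label{metric}
(1+t)^2d\theta_1^2+(1-t)^2d\theta_2^2+(a^{-2}+b^{-2})\,dt^2+|dw|^2.
\end{equation}
The vector $(ae^{ia\theta_1},be^{ib\theta_2},0)$ is normal to it, and the
second fundamental form in this direction is
\begin{equation}\label{sff}
-a^2(1+t)\,d\theta_1^2-b^2(1-t)\,d\theta_2^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{counter}]
Take $k$ distinct rational points $(r_l,s_l)$ of the unit circle with
$0<r_l<s_l$, and let $L$ be a positive common multiple of all the
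numerators. The integers $a_l=L/r_l$ and $b_l=L/s_l$ form $k$ distinct
unordered pairs with $a_l^{-2}+b_l^{-2}=L^{-2}$. By \eqref{metric}, the maps
$F_l=F_{a_l,b_l}$ induce the same metric.

Let $0<\epsilon<\delta<1/2$. Since $n-1\geq3$, there is a real analytic
embedding $c\colon\T^2\to\R^{n-1}$ with $|c|<\delta$. Set
$$
M^n=\{(\theta,y)\in N^{n+1}:|y-c(\theta)|=\epsilon\}
\cong\T^2\times\Sp^{n-2},\qquad f_l=F_l|_M.
$$
Two points of $N^{n+1}$ have the same image under $F_l$ only if they are of
the form $(\theta,y)$ and $(\theta+\vartheta,y)$, with $\vartheta$ in a fixed
finite subgroup of $\T^2$. If both lie in $M^n$, then
$|c(\theta+\vartheta)-c(\theta)|\leq2\epsilon$. As $c$ is injective and
$\T^2$ is compact, this forces $\vartheta=0$ once $\epsilon$ is small. So the
$f_l$ are embeddings, and they induce the same metric.

Let $\zeta\neq0$ be normal to $f_l$ at $(\theta,y)$. The map
$F_l(\theta,\cdot\,)$ is affine, so it takes the fiber of $M^n$ over $\theta$
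to an ellipsoid in an affine subspace of dimension $n-1$. If $\zeta$ is not
orthogonal to this subspace, then $A_\zeta$ is definite on the tangent space
of the fiber, which has dimension $n-2\geq2$. If it is orthogonal, then
$\zeta$ is normal to $F_l$, because $M^n\to\T^2$ is a submersion. For the same
reason, the restriction of \eqref{sff} to $M^n$ is definite on a plane.
Hence $f_l$ is elliptic.

As $\delta\to0$, the image $f_l(M)$ converges in the Hausdorff distance to
the product of two circles of radii $1/a_l$ and $1/b_l$. These flat tori are
pairwise nonisometric, and congruence of compact sets is preserved under
Hausdorff limits. Therefore the images are pairwise noncongruent for small
$\delta$. This settles the case $p=2$.

For $p>2$ we use the embeddings $(f_l,\varphi)$ with
$\varphi\in\mathcal V^{p-2}$, where $\mathcal V$ is the space of polynomials
of degree at most two in the coordinates of $f_1$. They induce the same
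metric, and their images are pairwise noncongruent if $\varphi$ is small. It
suffices to show that each one is elliptic for almost every $\varphi$.

A normal vector of the form $(\zeta,0)$ is normal to $f_l$, and has already
been dealt with. For a normal vector $(\zeta,v)$ at $x$ with $|v|=1$, the
second fundamental form is $\Hess\la\varphi,v\ra+\la\alpha_l,\zeta^\perp\ra$.
Here the Hessian, the second fundamental form $\alpha_l$ and the normal
component $\zeta^\perp$ refer to $f_l$. A quadratic form that is definite on
no plane is a product $\lambda\mu$ of linear forms with $|\lambda|=1$. So
ellipticity can fail only if
$$
\Hess\la\varphi,v\ra(x)=\lambda\mu-\la\alpha_l(x),\zeta^\perp\ra
$$
for some $(x,v,\zeta^\perp,\lambda,\mu)$. These tuples form a manifold of
dimension $n+(p-3)+2+(2n-1)=3n+p-2$. For each tuple the equation imposes
$n(n+1)/2$ independent affine conditions on $\varphi$, since $\mathcal V$
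realizes every $2$-jet at $x$. The assumption on $p$ is equivalent to
$3n+p-2<n(n+1)/2$. Thus the bad maps $\varphi$ lie in a smooth image of a
manifold of dimension less than $\dim\mathcal V^{p-2}$, which has measure
zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{answer}]
By Lemma~\ref{four}, $n\leq3$ forces $p=1$. There are no elliptic curves. An
elliptic surface in $\R^3$ has positive curvature, so \cite{CV,He} apply. For
$n\geq3$, an elliptic hypersurface has no totally geodesic points, and a
compact hypersurface without such points is rigid by \cite{Sa}. The negative
statements follow from Theorem~\ref{counter}.
\end{proof}

\subsection*{Bendings of spheres}

We now use the associated family of a minimal real Kaehler submanifold; see
\cite{DGK}. Ours is a product of four Enneper surfaces, modified by a complex
rotation so that every normal vector involves at least three factors.

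\begin{proof}[Proof of Theorem~\ref{spheres}]
A dot will denote the complex bilinear extension of the Euclidean inner
product. Let $J$ be an orthogonal complex structure of $\R^4$ such that
$Je_j\neq\pm e_l$ for all $j,l$, for instance left multiplication by the
quaternion $(\mathbf i+\mathbf j)/\sqrt2$. The vectors
$h_j=\sqrt2\,e_j+iJe_j\in\C^4$ satisfy $h_j\cdot h_l=\delta_{jl}$. The
$J$-invariant planes $\spa\{e_j,Je_j\}$ are distinct, so any two of them span
$\R^4$. Hence, if $0\neq\zeta\in\R^4$, then $\zeta\cdot h_j=0$ for at most one
index $j$.

Define $\Phi\colon\C^4\to\C^4\times\C^4\times\C^4$ by
$$
\Phi(z)=\sum_{j=1}^4\Big(\big(z_j-\tfrac13z_j^3\big)e_j,\
i\big(z_j+\tfrac13z_j^3\big)e_j,\ z_j^2h_j\Big).
$$
Then $d\Phi\cdot d\Phi=0$ and $\Phi\cdot\Phi=-\frac13\sum z_j^4$. Since
\begin{equation}\label{re}
2\,|\re(e^{is}v)|^2=|v|^2+\re(e^{2is}\,v\cdot v),
\end{equation}
the maps
$$
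F_s\colon\C^4\times\R^{n-7}=\R^{n+1}\to\R^{n+5},\qquad
F_s(z,w)=\big(\re(e^{is}\Phi(z)),w\big),
$$
all induce the metric $g=\frac12|d\Phi|^2+|dw|^2$. This metric agrees with
the Euclidean one at the origin, and it is invariant under
$\rho(z,w)=(iz,w)$.

At the origin, the normal space of $F_s$ is the third copy of $\R^4$, and the
second fundamental form in the direction $\zeta\neq0$ is
$$
2\re\Big(e^{is}\sum_j(\zeta\cdot h_j)\,dz_j^2\Big).
$$
It has at least three positive and three negative eigenvalues. By
compactness, there is a ball $N^{n+1}$ around the origin on which every $F_s$
is an embedding and every nonzero normal vector has this property.

Put $u=\re\sum z_j^4$ and $\Omega=\{(1+\delta u(x))x:x\in\Sp^n\}$. For small
$\delta>0$ this is a $\rho$-invariant hypersurface of $\R^{n+1}$ with definite
second fundamental form, and
$$
\int_\Omega u=(n+4)\,\delta\int_{\Sp^n}u^2+O(\delta^2)\neq0.
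$$
Let $M^n=\epsilon\Omega$ with the metric induced by $g$, and let
$f_s=F_s|_M$. For small $\epsilon$, the second fundamental form $I\!I$ of
$M^n$ in $(N^{n+1},g)$ is positive definite for a suitable unit normal, and
$\int_Mu\neq0$. After rescaling by $1/\epsilon$, the metric of $M^n$ tends
smoothly to the round one as $\delta,\epsilon\to0$.

The second fundamental form of $f_s$ in a nonzero normal direction is
$a\,I\!I+Q_\zeta$, where $(a,\zeta)\neq0$ and $Q_\zeta$ is the restriction to
$TM$ of the second fundamental form of $F_s$ in the direction $\zeta$. Since
$TM$ is a hyperplane, if $\zeta\neq0$ then $Q_\zeta$ is positive definite on
one plane and negative definite on another. We use the first plane if
$a\geq0$, the second if $a<0$, and any plane if $\zeta=0$. This shows that
$f_s$ is elliptic.

Finally, $\int_M\Phi=0$ by $\rho$-invariance, because $\Phi$ contains only
monomials of degrees one, two and three. By \eqref{re}, the integral over
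$f_s(M)$ of the squared distance to its center of mass equals
$$
\text{const}-\frac16\re\Big(e^{2is}\int_M\sum_jz_j^4\Big).
$$
This is a congruence invariant of the image. Since $\int_Mu\neq0$, it is
strictly monotone for $s$ in some interval.
\end{proof}

\section{Isometric pairs in codimension two}\label{pairs}

From now on $f$ and $\hat f$ are as in Theorem~\ref{main}. Objects associated
with $\hat f$ carry a hat, and tangent vectors are identified with their
images under $df$. We refer to \cite{DT} for the basic facts of submanifold
theory. Our starting point is the case $p=q=2$ of the main proposition in
Section~4 of \cite{FG}; see also \cite{DG}. It does not use ellipticity.

\begin{proposition}[\cite{FG}]\label{common}
Let $f,\hat f\colon M^n\to\R^{n+2}$, $n\geq5$, be isometric immersions of a
compact manifold. At every point of $M^n$ there are unit normal vectors $\xi$
of $f$ and $\hat\xi$ of $\hat f$ such that $A_\xi=\hat A_{\hat\xi}$.
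\end{proposition}

For a one-form $\sigma$ and an endomorphism $A$, write
$(\sigma\wedge A)(X,Y)=\sigma(X)AY-\sigma(Y)AX$. If $\sigma\neq0$ and
$\sigma\wedge A=0$, then $A$ vanishes on $\ker\sigma$. Hence
\begin{equation}\label{inj}
\sigma\mapsto\sigma\wedge A\ \text{ is injective if }
\operatorname{rank}A\geq2.
\end{equation}

We call orthonormal normal frames $\{\xi,\eta\}$ and $\{\hat\xi,\hat\eta\}$
{\it adapted} if $A_\xi=\hat A_{\hat\xi}$, and we then write $A=A_\eta$ and
$\hat A=\hat A_{\hat\eta}$. For smooth adapted frames on an open set, put
$\psi=\la\nabla^\perp\eta,\xi\ra$ and
$\hat\psi=\la\hat\nabla^\perp\hat\eta,\hat\xi\ra$. The Codazzi equations for
$\eta$ and $\hat\eta$ read
\begin{equation}\label{cod1}
d^\nabla A=\psi\wedge A_\xi,\qquad d^\nabla\hat A=\hat\psi\wedge A_\xi,
\end{equation}
while comparing those for $\xi$ and $\hat\xi$ gives
\begin{equation}\label{cod2}
\psi\wedge A=\hat\psi\wedge\hat A.
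\end{equation}

Let $U\subset M^n$ be the open set of points at which no isometry between the
normal spaces takes the second fundamental form of $f$ to that of $\hat f$.

\begin{lemma}\label{frames}
The set $U$ is not empty. At each of its points there are adapted frames for
which $A$ and $\hat A$ are positive semidefinite of rank two. They are unique
up to the sign of $(\xi,\hat\xi)$, and are locally smooth. Moreover, $A$ and
$\hat A$ are linearly independent, have the same kernel $D$, and have the same
determinant on $D^\perp$.
\end{lemma}

\begin{proof}
Suppose that $U$ is empty. Since $\zeta\mapsto A_\zeta$ is injective, the
isometry between the normal spaces is unique and smooth. By \eqref{inj} and
\eqref{cod2} it preserves the normal connections. Then $f$ and $\hat f$ are
congruent, contrary to our assumption.

At $x\in U$, take adapted frames given by Proposition~\ref{common}. The Gauss
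equation says that $AX\wedge AY=\hat AX\wedge\hat AY$. If $A$ had rank at
least three, then $\hat A=\pm A$ by the Beez--Killing lemma, which is
impossible on $U$. So $A$ has rank two, and is semidefinite by ellipticity.
The same identity shows that $\hat A$ has the same image as $A$, and the same
determinant on it. Hence $\hat A$ is also semidefinite. We choose the signs of
$\eta$ and $\hat\eta$ so that both are nonnegative. Being distinct and of
equal determinant on $D^\perp$, they are linearly independent.

By Lemma~\ref{four}, $A_\xi(D)\neq0$, so $A_\xi$, $A$ and $\hat A$ are linearly
independent. Therefore the kernel of the bundle map
$(\zeta,\hat\zeta)\mapsto A_\zeta-\hat A_{\hat\zeta}$ over $U$ is the line
spanned by $(\xi,\hat\xi)$. Uniqueness and smoothness follow.
\end{proof}

In particular, $\eta$ and $\hat\eta$ are globally defined on $U$. Let $P$ be
the automorphism of $TM/D$ given by $\hat A=AP$. Its eigenvalues are
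$\lambda$ and $1/\lambda$ with $\lambda>1$, so $\tr P>2$.

Consider the bundles $\eta^\perp=TM\oplus\R\xi$ and
$\hat\eta^\perp=TM\oplus\R\hat\xi$, with the connections obtained by
projecting the Euclidean one. Let $\tau\colon\eta^\perp\to\hat\eta^\perp$ be
the isometry that is the identity on $TM$ and takes $\xi$ to $\hat\xi$. It is
parallel because $A_\xi=\hat A_{\hat\xi}$. Regarding $\eta$ as a map into
$\Sp^{n+1}$, set
$$
\Delta=(\R\eta\oplus\operatorname{Im}d\eta)^\perp\subset\R^{n+2}.
$$

\begin{proposition}\label{local}
On $U$ the following hold.
\begin{enumerate}
\item[$(a)$] $\ker d\eta=D$ and $d\hat\eta=\tau\circ d\eta\circ P$. In
particular, $D$ is integrable.
\item[$(b)$] $P$ is invariant under the local flows of sections of $D$.
\item[$(c)$] $\Delta$ has dimension $n-1$, contains $D$, is constant along the
leaves of $D$, and is nowhere orthogonal to $\xi$.
\end{enumerate}
Moreover, $\tr P(x_k)\to2$ whenever $x_k\in U$ converges to a point outside
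$U$.
\end{proposition}

\begin{proof}
For $S\in D$, equation \eqref{cod2} gives $\psi(S)A=\hat\psi(S)\hat A$. Hence
$\psi$ and $\hat\psi$ vanish on $D$. Since $\det P=1$, we have
$(\psi\circ P)\wedge\hat A=\psi\wedge A$, so $\hat\psi=\psi\circ P$ by
\eqref{inj} and \eqref{cod2}. Now $(a)$ follows from
$$
\omega:=d\eta=-A+\psi\,\xi,\qquad
\hat\omega:=\tau^{-1}d\hat\eta=-\hat A+\hat\psi\,\xi.
$$

Both $\omega$ and $\hat\omega$ are closed as one-forms with values in
$\eta^\perp$, since $\tau$ is parallel. Let $S$ be a section of $D$, and let
$X,X'$ be vector fields with $X'=PX$ modulo $D$. Then
$$
\omega([S,X'])=\nabla_S(\omega(X'))=\nabla_S(\hat\omega(X))
=\hat\omega([S,X])=\omega(P[S,X]).
$$
So the Lie derivative of $P$ along $S$ vanishes, which is $(b)$.

The map $\eta$ has constant rank two, and $\operatorname{Im}d\eta$ is the
tangent plane of its local image. Thus $\Delta$ has dimension $n-1$ and is
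constant along the leaves. It contains $D$ by the formula for $\omega$. If
$\xi\perp\Delta$, then $\xi=\omega(X)$ for some $X$. This gives $AX=0$, hence
$X\in D$ and $\omega(X)=0$, a contradiction. This proves $(c)$.

Finally, let $x_k\to x\notin U$. Along a subsequence the frames converge to
adapted frames at $x$ with $A,\hat A\geq0$, and $A$ has rank two by
ellipticity. The isometry that identifies the second fundamental forms at $x$
takes $\xi$ to $\hat\xi$, by the injectivity of $\zeta\mapsto A_\zeta$. So it
takes $\eta$ to $\pm\hat\eta$, and hence $\hat A=A$ at $x$. The nonzero
eigenvalues of $A(x_k)$ stay away from zero, and therefore $\tr P(x_k)\to2$.
\end{proof}

\section{The global structure}\label{global}

In this section we show that $U$ is dense and that $\eta$ extends smoothly to
$M^n$. The main tool is unique continuation on a surface transverse to $D$.
It cannot be applied directly, because $\eta$ is not known to have even a
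limit at the boundary of $U$. We therefore work in the unit normal bundle,
and first move along the leaves to points where $\eta$ can be controlled.

\subsection*{The closure of the normal field}

Let $\pr\colon\mathcal N\to M^n$ be the unit normal bundle of $f$. Set
$$
\Gamma=\eta(U)\subset\mathcal N,\qquad K=\overline\Gamma,\qquad
K_0=K\setminus\Gamma=K\setminus\pr^{-1}(U).
$$
Given $\zeta\in\mathcal N$, we write $\xi$ for a unit normal vector orthogonal
to $\zeta$.

For $\zeta\in K$, the operator $A_\zeta$ is nonnegative, and by ellipticity it
has rank exactly two. So, on a neighborhood of $K$ in $\mathcal N$, the two
largest eigenvalues of $A_\zeta$ are separated from the remaining $n-2$. Let
$D_\zeta$ be the sum of the eigenspaces of the latter. It depends smoothly on
$\zeta$, and $D_\zeta=\ker A_\zeta$ on $K$. The horizontal lifts of these
spaces by the normal connection form a smooth distribution $\mathcal D$ near
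$K$. Let $\mathcal G$ be the group of diffeomorphisms of $\mathcal N$
generated by the flows of the compactly supported sections of $\mathcal D$.

\begin{lemma}\label{invariant}
The sets $\Gamma$, $K$ and $K_0$ are invariant under $\mathcal G$.
\end{lemma}

\begin{proof}
Since $\eta$ is constant along $D$, the distribution $\mathcal D$ is tangent
to $\Gamma$. So an integral curve that starts in $\Gamma$ stays there for an
open interval of time, on which $\tr P$ is a constant greater than two. By
the last assertion of Proposition~\ref{local}, at a finite endpoint of this
interval the curve still lies over $U$, and hence in $\Gamma$. Thus $\Gamma$
is invariant, and then so are $K$ and $K_0$.
\end{proof}

Let $\tilde K$ be the closure of $\{(\eta(x),\Delta(x)):x\in U\}$ in the
product of $\mathcal N$ with the Grassmannian of $(n-1)$-planes of $\R^{n+2}$.
It projects onto $K$. By Proposition~\ref{local}$(c)$ and continuity, if
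$(\zeta,\Delta)\in\tilde K$, then
\begin{equation}\label{delta}
D_\zeta\subset\Delta\subset\zeta^\perp\qquad\text{and}\qquad
(g\zeta,\Delta)\in\tilde K\ \text{ for all }g\in\mathcal G.
\end{equation}
We denote by $\nu$ a unit vector of $\Delta$ orthogonal to $D_\zeta$.

\begin{lemma}\label{transversal}
For every $(\zeta,\Delta)\in\tilde K$ we have $\la\xi,\nu\ra\neq0$.
\end{lemma}

\begin{proof}
Suppose that $\la\xi,\nu\ra=0$, so that $\Delta$ is a hyperplane of the
tangent space. Given $S\in D_\zeta$, take a compactly supported section of
$\mathcal D$ whose value at $\zeta$ is the lift of $S$, and let $\zeta(t)$ be
its integral curve through $\zeta$. By \eqref{delta}, any field
$X(t)\in D_{\zeta(t)}$ takes values in the fixed space $\Delta$. Hence
$\la A_\xi S,X(0)\ra=\la X'(0),\xi\ra=0$. Thus $A_\xi(D_\zeta)\perp D_\zeta$,
and by Corollary~\ref{mixed} we may choose $S$ with
$\la A_\xi S,\nu\ra\neq0$.

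Extend $\xi$ and $\nu$ continuously along $\zeta(t)$. Since
$\nu'(0)\in\Delta$,
$$
\frac{d}{dt}\Big|_{t=0}\la\xi,\nu\ra=-\la A_\xi S,\nu\ra\neq0.
$$
So $\la\xi,\nu\ra$ changes sign along the curve. By continuity, it also
changes sign along the integral curve of the same section through $\eta(x)$,
for $x\in U$ with $(\eta(x),\Delta(x))$ close to $(\zeta,\Delta)$. That curve
lies in $\Gamma$, which contradicts Proposition~\ref{local}$(c)$.
\end{proof}

We say that $\zeta\in K$ is {\it regular} if $\la A_\xi S,S\ra\neq0$ for some
$S\in D_\zeta$. This is an open condition on $K$.

\begin{lemma}\label{regular}
Every orbit of $\mathcal G$ in $K$ contains a regular point.
\end{lemma}

\begin{proof}
Let $C$ be the closure of the orbit. It is compact and invariant. By
\eqref{delta} there is $\Delta$ with $C\times\{\Delta\}\subset\tilde K$, and
$f(\pr C)$ lies in a translate of $\Delta$. We may assume that it lies in
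$\Delta$ itself.

Let $\zeta\in C$ be a maximum point of $|f\circ\pr|^2$ on $C$. Given a unit
vector $S\in D_\zeta$, take $\zeta(t)$ as in the previous proof and put
$c(t)=f(\pr\zeta(t))\in\Delta$. At $t=0$ we have $\la c,S\ra=0$ and
$1+\la c,c''\ra\leq0$. The first relation holds for every $S$, so $c(0)$ is a
multiple of $\nu$. The second then gives $\la c''(0),\nu\ra\neq0$. As
$c''(0)\in\Delta=D_\zeta\oplus\R\nu$, Lemma~\ref{transversal} yields
$$
\la A_\xi S,S\ra=\la c''(0),\xi\ra=\la c''(0),\nu\ra\la\nu,\xi\ra\neq0.
$$
Hence $\zeta$ is regular, and so are the points of the orbit near it.
\end{proof}

\subsection*{Unique continuation}

We will use the similarity principle of Carleman, Bers and Vekua in the
following form; see \cite{Ve}. {\it If a Lipschitz function $q$ on a disc in
$\C$ satisfies $|\bar\partial q|\leq C|q|$ almost everywhere, then $q=e^sh$
with $s$ continuous and $h$ holomorphic.} For another use of unique
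continuation in connection with Cohn-Vossen's theorem, see \cite{GS}.

\begin{proposition}\label{uc}
Let $\zeta_0\in K_0$ be regular, let $x_0=\pr\zeta_0$, and let
$\Sigma_0\subset M^n$ be a sufficiently small disc through $x_0$, of
dimension two and transverse to $D_{\zeta_0}$. Then, near $\zeta_0$, the sets
$K$ and $K_0$ are smooth submanifolds of $\mathcal N$ of dimensions $n$ and
$n-2$. Moreover, $\Sigma_0\setminus\{x_0\}\subset U$, and the eigenline of
the larger eigenvalue of $P$, viewed in $T\Sigma_0\cong TM/D$, has negative
index at $x_0$.
\end{proposition}

\begin{proof}
The three-dimensional manifold $Y=\pr^{-1}(\Sigma_0)$ is transverse to
$\mathcal D$ at $\zeta_0$. Composing the flows of a local frame of
$\mathcal D$, we identify a neighborhood of $\zeta_0$ in $\mathcal N$ with an
open subset of $\R^{n-2}\times Y$. By Lemma~\ref{invariant}, each of
$\Gamma$, $K$ and $K_0$ is locally the product of $\R^{n-2}$ with its
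intersection with $Y$. In particular, $\zeta_0$ lies in the closure of
$\Gamma\cap Y$.

We first construct smooth frames near $x_0$. Choose a smooth field
$S(\zeta)\in D_\zeta$ near $\zeta_0$ with $\la A_\xi S,S\ra\neq0$ at
$\zeta_0$. The function $\zeta\mapsto\la A_\zeta S(\zeta),S(\zeta)\ra$
vanishes on $K$. Its derivative at $\zeta_0$ along the fiber of $\mathcal N$
is $\pm\la A_\xi S,S\ra\neq0$. So, in a neighborhood of $\zeta_0$, its zero
set is the image of a smooth unit normal field $\tilde\eta$, defined on a
neighborhood $V$ of $x_0$, and $K$ is contained in this image. Consequently
$$
U_1=\{x\in U\cap V:\eta(x)=\tilde\eta(x)\}
$$
is open and closed in $U\cap V$, and $x_0$ lies in the closure of
$U_1\cap\Sigma_0$.

Complete $\tilde\eta$ to a smooth orthonormal normal frame
$\{\xi,\tilde\eta\}$ on $V$, and put $A=A_{\tilde\eta}$. Since $x_0\notin U$,
the map $\hat\zeta\mapsto\hat A_{\hat\zeta}$ is injective near $x_0$. Hence
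the vector $\hat\zeta$ that minimizes the Hilbert--Schmidt norm of
$\hat A_{\hat\zeta}-A_\xi$ is smooth there, and it has unit length at $x_0$.
Let $\hat\xi=\hat\zeta/|\hat\zeta|$. Complete it to a smooth orthonormal frame
$\{\hat\xi,\hat\eta\}$ such that $\hat A=\hat A_{\hat\eta}$ equals $A$ at
$x_0$. Shrink $V$ and $\Sigma_0\subset V$ so that $A$ and $\hat A$ have
positive trace on $V$ and restrict to positive definite forms $\gamma$ and
$\hat\gamma$ on $\Sigma_0$.

On $U_1$ these are the frames of Lemma~\ref{frames}. At the points of
$V\setminus U$ they are adapted and satisfy $\hat A=\pm A$, so $\hat A=A$
there. Thus the smooth tensor $B=\hat A-A$ vanishes on the boundary of $U_1$
in $V$.

We now estimate $B$ on $U_1$. The letter $C$ stands for constants that are
uniform near $x_0$. They exist because the frames, and hence $\psi$ and
$\hat\psi$, are smooth on all of $V$. By \eqref{cod1} and \eqref{cod2},
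$$
d^\nabla B=(\hat\psi-\psi)\wedge A_\xi,\qquad
(\hat\psi-\psi)\wedge A=-\hat\psi\wedge B.
$$
Together with \eqref{inj}, these give $|d^\nabla B|\leq C|B|$. Let
$\beta=\hat\gamma-\gamma$ be the restriction of $B$ to $\Sigma_0$. On
$U_1\cap\Sigma_0$ the tensor $B$ vanishes on $D$, which is uniformly
transverse to $\Sigma_0$. Hence $0<|B|\leq C|\beta|$ there.

Take isothermal coordinates for $\gamma+\hat\gamma$ on $\Sigma_0$. For
$k=1,2$ we have
$$
\partial_1\beta_{2k}-\partial_2\beta_{1k}
=\la d^\nabla B(\partial_1,\partial_2),\partial_k\ra
+\la B\partial_2,\nabla_{\partial_1}\partial_k\ra
-\la B\partial_1,\nabla_{\partial_2}\partial_k\ra.
$$
On $U_1\cap\Sigma_0$ the right-hand side is bounded by $C|\beta|$. There we
also have $\det\gamma=\det\hat\gamma$, which in these coordinates means that
$\beta_{11}+\beta_{22}=0$. Define
$$
q=\beta_{11}-i\beta_{12}\ \text{ on }U_1\cap\Sigma_0,\qquad
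q=0\ \text{ on }\Sigma_0\setminus U_1.
$$
On $U_1\cap\Sigma_0$,
$$
2\bar\partial q=(\partial_2\beta_{12}-\partial_1\beta_{22})
+i(\partial_2\beta_{11}-\partial_1\beta_{21}),
$$
so $|\bar\partial q|\leq C|q|$. The function $q$ is Lipschitz, being the
extension by zero of the restriction of a smooth function to an open set on
whose boundary it vanishes. Its derivative is zero almost everywhere on its
zero set. Therefore the inequality holds almost everywhere on $\Sigma_0$.

Now $q$ is nonzero exactly on $U_1\cap\Sigma_0$, which accumulates at $x_0$
but does not contain it. By the similarity principle, $x_0$ is an isolated
zero of $q$, with winding number $m\geq1$. After shrinking $\Sigma_0$, we get
$\Sigma_0\setminus\{x_0\}\subset U_1$. Near $\zeta_0$, this gives
$K\cap Y=\tilde\eta(\Sigma_0)$ and $K_0\cap Y=\{\zeta_0\}$. The first
assertion follows from the product structure.

If $Pv=\lambda v$ with $\lambda>1$, then
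$\beta(v,\cdot\,)=\frac{\lambda-1}{\lambda+1}(\gamma+\hat\gamma)(v,\cdot\,)$.
So $v$ spans the positive eigenline of the traceless matrix $(\beta_{jk})$.
This line makes the angle $-\frac12\arg q$ with $\partial_1$, and its index is
$-m/2$.
\end{proof}

\subsection*{Proofs of the rigidity statements}

It remains to descend from $K$ to $M^n$, and then to carry out Cohn-Vossen's
index count \cite{CV} on the space of leaves.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{invariant} and \ref{regular} and Proposition~\ref{uc}, $K$ is a
compact $n$-dimensional submanifold of $\mathcal N$. Moreover, $K_0$ is a
finite, possibly empty, union of compact submanifolds of dimension $n-2$.

We claim that $\pr|_K$ is a local diffeomorphism. If not, at some
$\zeta\in K_0$ the unit vertical vector $v$ is tangent to $K$. Let
$G\colon\mathcal N\to\Sp^{n+1}$ be the Gauss map, so that $dG(v)=\pm\xi$.
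Choose $x_k\in U$ with $\eta(x_k)\to\zeta$ and $\Delta(x_k)\to\Delta$, and
vectors $v_k\to v$ tangent to $K$ at $\eta(x_k)$. Then $dG(v_k)$ lies in the
image of $d\eta$ at $x_k$, which is orthogonal to $\Delta(x_k)$. In the limit
$\xi\perp\Delta$, contrary to Lemma~\ref{transversal}.

So $\pr|_K$ is a covering of $M^n$. The points of $U$ have only one preimage,
and hence it is a diffeomorphism. Therefore $\eta$ extends smoothly to $M^n$,
the operator $A_\eta$ is everywhere nonnegative of rank two, and
$M^n\setminus U$ has codimension two. By continuity,
$\ker d\eta=D=\ker A_\eta$ on all of $M^n$.

The leaves of $D$ are the components of the level sets of the constant rank
map $\eta$, so they are compact. Their holonomy is trivial, since $\eta$ is
injective on small transversals. By Reeb stability, the leaf space is a closed
surface $\Sigma$, and $M^n\to\Sigma$ is a fiber bundle. By
Lemma~\ref{invariant}, each of the finitely many components of
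$M^n\setminus U$ is a fiber. This proves $(iii)$.

By Proposition~\ref{local}$(b)$, the eigenline of the larger eigenvalue of $P$
descends to a line field on the complement of a finite subset of $\Sigma$. Its
index at each point of this subset is negative, by Lemma~\ref{regular} and
Proposition~\ref{uc}. The Poincar\'e--Hopf theorem gives $\chi(\Sigma)\leq0$,
which proves $(i)$.

For $(ii)$ we use a ruled extension, as in \cite{DG} and \cite{FG}. The map
$\hat\zeta\mapsto\hat A_{\hat\zeta}$ is injective at every point: on $U$ by
the proof of Lemma~\ref{frames}, and elsewhere by the ellipticity of $f$. So
the conditions $\hat A_{\hat\xi}=A_\xi$ and $\tr\hat A_{\hat\eta}>0$ extend
$\tau$, $\hat\eta$ and $P$ smoothly to $M^n$. By continuity, $\tau$ is parallel
and $d\hat\eta=\tau\circ d\eta\circ P$ everywhere.

The line bundle $\Lambda=\Delta\cap D^\perp\subset\eta^\perp$ is transverse to
$TM$ by Lemma~\ref{transversal}. Hence
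$$
F(v)=f(x)+v,\qquad\hat F(v)=\hat f(x)+\tau v,\qquad v\in\Lambda_x,
$$
are immersions on a tubular neighborhood $N^{n+1}$ of the zero section $j$ of
$\Lambda$. For a local section $v$ of $\Lambda$ we have
$$
\la dv,\eta\ra=-\la v,d\eta\ra=0,\qquad
\la d(\tau v),\hat\eta\ra=-\la v,d\eta\circ P\ra=0.
$$
Since $\tau$ is parallel, it follows that $d\hat F=\tau\circ dF$, so $F$ and
$\hat F$ induce the same metric. It also follows that their Gauss maps at
$v\in\Lambda_x$ are $\eta(x)$ and $\hat\eta(x)$, which have rank two. Their
second fundamental forms restrict to $A$ and $\hat A$ on $M^n$. They are
therefore semidefinite along $M^n$, and, having constant rank, on all of
$N^{n+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cv}]
Suppose that the submanifold is not rigid. The fibers in
Theorem~\ref{main}$(i)$ are connected, so $\pi_1(M)\to\pi_1(\Sigma)$ is onto.
Hence $b_1(M)\geq b_1(\Sigma)\geq1$. By Myers' theorem this excludes positive
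Ricci curvature. Finally, Theorem~\ref{main}$(ii)$ provides a shape operator
of rank two at every point.
\end{proof}

\begin{remark}
Part $(iii)$ of Theorem~\ref{main} gives a uniqueness statement that needs no
topological assumption. Let $f\colon M^n\to\R^{n+2}$, $n\geq5$, be an elliptic
immersion of a compact manifold. If an isometric immersion of $M^n$ into
$\R^{n+2}$ is congruent to $f$ on some nonempty open set, then it is congruent
to $f$ on all of $M^n$.
\end{remark}

\end{document}
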